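\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\theoremstyle{definition}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{definition}[equation]{Definition}
\newtheorem{example}[equation]{Example}
\newtheorem{question}[equation]{Question}
\newtheorem{remark}[equation]{Remark}
\numberwithin{equation}{section}

\newcommand{\bA}{\mathbf{A}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\caD}{\mathcal{D}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fd}{\mathfrak{d}}
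\newcommand{\fm}{\mathfrak{m}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\fpt}{fpt}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\mld}{mld}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\dv}{div}

\title[$\caD$-modules and log canonicity]{On $\caD$-modules generated by powers of $f$ and log canonicity in large characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $f$ be a power series in $n\geq2$ variables over an algebraically closed field of characteristic $p$. We prove that, once $p$ exceeds a bound depending only on $n$, the hypersurface $f=0$ is log canonical if and only if $f^{p-n+1}\notin(x_1^p,\dots,x_n^p)$. Equivalently, $1/f^p$ lies in the $\caD$-module generated by $1/f^{n-1}$. The exponent is optimal. This is an analogue for log canonicity of Fedder's criterion for $F$-purity. It requires no ordinarity hypothesis, no bound on the degree, no resolution of singularities of $f$ and no lifting. We extend it to all local complete intersections of a given dimension and to pairs with coefficients in a DCC set, and we deduce gaps in the set of $F$-pure thresholds. The main step is a comparison between multiplier ideals and Frobenius roots which is uniform over all ideals.
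\end{abstract}

\maketitle

\section{Introduction}

\subsection{The module $\caD\frac{1}{f^{n-1}}$ and log canonicity}

We fix an integer $n\geq2$. Let $k$ be an algebraically closed field of characteristic $p>0$ and let $R=k[[x_1,\dots,x_n]]$, with maximal ideal $\fm$. Let $\caD$ be the ring of operators generated by $R$ and $\partial_1,\dots,\partial_n$, without divided powers. For $0\neq f\in\fm$, these operators commute with $f^p$, so there is a chain of $\caD$-modules
\[
\caD\tfrac1f\subseteq\caD\tfrac1{f^2}\subseteq\dots\subseteq\caD\tfrac1{f^p}=R\tfrac1{f^p}.
\]
Its $j$-th term equals the last one exactly when $f^{p-j}$ lies outside $\fm^{[p]}=(x_1^p,\dots,x_n^p)$. Thus Fedder's criterion \cite{Fed} says that $R/(f)$ is $F$-pure if and only if the chain is constant.

The counterpart of $F$-purity in birational geometry is log canonicity. We call $f$ \emph{log canonical} if the pair $(\Spec R,\dv f)$ is. This is a condition on all divisorial valuations; see Definition \ref{d:lc}. Hara and Watanabe \cite{HW} proved that $F$-purity implies log canonicity. The converse fails for arbitrarily large $p$, as the cone over a supersingular elliptic curve shows. For a fixed log canonical polynomial with integer coefficients, $F$-purity is conjectured to hold at infinitely many primes \cite{MTW}. This is an open arithmetic problem, tied to ordinarity \cite{MS}.

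We show that log canonicity is nevertheless detected by Frobenius, at the $(n-1)$-st term of the chain. Here is the hypersurface case of our main result, Theorem \ref{t:main}. We write $\fpt$ for the $F$-pure threshold.

\begin{theorem}\label{t:hyp}
There are constants $p_0$ and $\delta>0$, depending only on $n$, such that for all $p\geq p_0$ and all $0\ne f\in\fm$ the following are equivalent:
\begin{enumerate}
\item $f$ is log canonical;
\item $f^{p-n+1}\notin\fm^{[p]}$;
\item $\caD\frac1{f^{n-1}}=R\frac1{f^p}$;
\item $\fpt(f)\geq1-\frac{n-2}{p-1}$;
\item $\fpt(f)\geq1-\delta$.
\end{enumerate}
\end{theorem}

The point is the order of the quantifiers: $p_0$ is chosen before $f$. The singularity need not be isolated, and the degree and Milnor number may be much larger than $p$. Such an $f$ is not known to have a log resolution, and a log resolution, if it exists, need not lift modulo $p^2$.

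\begin{example}\label{e:fermat}
The exponent $p-n+1$ cannot be increased. For $a<p$, the $a$-th power of $x_1^{d_1}+\dots+x_n^{d_n}$ lies outside $\fm^{[p]}$ if and only if $a\leq\sum_i\lfloor(p-1)/d_i\rfloor$. Take all $d_i=n$ and $p\equiv-1\pmod n$. Then this sum is $p-n+1$, and blowing up the origin shows that the polynomial is log canonical.
\end{example}

\begin{example}
The bound $p_0$ must grow at least doubly exponentially with $n$. Let $d_1,d_2,\ldots=2,3,7,43,\dots$ be Sylvester's sequence and $S=d_1\cdots d_n$, so that $\sum_{i\leq n}1/d_i=1-1/S$. The monomial valuation with weights $S/d_i$ shows that $f=\sum x_i^{d_i}$ is not log canonical. For odd $p$ we have
\[
\textstyle\sum_i\lfloor(p-1)/d_i\rfloor\geq p-n+\frac12-\frac pS.
\]
So condition (2) holds at every odd prime with $n\leq p<S/2$.
\end{example}

\begin{remark}
Let $n\geq3$. The Hasse invariant is the polynomial function on $R/\fm^{[p]}$ sending $f$ to the coefficient of $(x_1\cdots x_n)^{p-1}$ in $f^{p-1}$. For $1\leq j<p$, its derivatives of order $j$ all vanish at $f$ if and only if $f^{p-1-j}\in\fm^{[p]}$. The theorem therefore gives a dichotomy. The order of vanishing of the Hasse invariant at $f$ is at most $n-2$ if $f$ is log canonical, and at least $\delta(p-1)$ otherwise. For smooth Calabi--Yau hypersurfaces, the bound $n-2$ is due to Ogus \cite{Ogu}, and its relation with $F$-pure thresholds to Bhatt and Singh \cite{BhS}.
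\end{remark}

The criterion extends to complete intersections, with a bound on $p$ that does not involve the embedding dimension.

\begin{corollary}\label{c:lci}
For each $d\geq2$ there is $p_1$ with the following property. Let $Z$ be a normal local complete intersection variety of dimension $d$ over $k$, where $p\geq p_1$, and let $z\in Z$ be a closed point. Write $\widehat\cO_{Z,z}=k[[x_1,\dots,x_{d+r}]]/(f_1,\dots,f_r)$ with $f_j\in\fm^2$. Then $Z$ is log canonical at $z$, that is, $\mld(z;Z)\geq0$, if and only if
\[
(f_1\cdots f_r)^{p-2d+1}\notin\fm^{[p]}.
\]
\end{corollary}

\subsection{Pairs and multiplier ideals}

By a \emph{valuation} we always mean a positive integer multiple $v$ of $\ord_E$, for a prime divisor $E$ over $\bA^n$ whose center is the origin. Its log discrepancy $A(v)$ is the same multiple of $1+\ord_E(K_{-/\bA^n})$. Valuations extend to $R$ by continuity.

\begin{definition}\label{d:lc}
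Let $\fa^c=\fa_1^{c_1}\cdots\fa_r^{c_r}$ be a formal product of nonzero ideals $\fa_j\subseteq\fm$ with real exponents $c_j\geq0$, and put $v(\fa^c)=\sum_jc_jv(\fa_j)$. We set
\begin{align*}
\cJ^-(\fa^c)&=\{h\in R\mid v(h)+A(v)\geq v(\fa^c)\text{ for all valuations }v\},\\
\cJ^+(\fa^c)&=\{h\in R\mid v(h)+A(v)> v(\fa^c)\text{ for all valuations }v\}.
\end{align*}
We say that $\fa^c$ is \emph{log canonical} if $\cJ^-(\fa^c)=R$. For a single ideal, $\lct(\fa)=\inf_vA(v)/v(\fa)$.
\end{definition}

Allowing divisors whose center merely contains the origin gives the same notion of log canonicity (Remark \ref{r:centers}). In characteristic zero, $\cJ^-(\fa^c)$ is the multiplier ideal of $\fa^{(1-\epsilon)c}$ for small $\epsilon>0$. For a real number $t\geq0$, put
\[
a_p(t)=\lfloor pt\rfloor-(n-1)\lceil t\rceil.
\]
Thus $a_p(1)=p-n+1$. Recall that a set of real numbers is \emph{DCC} if it contains no infinite strictly decreasing sequence.

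\begin{theorem}\label{t:main}
Let $\Lambda\subset\bR_{>0}$ be a DCC set. There are integers $p_0$ and $N$, depending only on $n$ and $\Lambda$, such that for all $p\geq p_0$ and all $\fa^c$ with exponents in $\Lambda$ the following are equivalent:
\begin{enumerate}
\item $\fa^c$ is log canonical;
\item $\prod_j\fa_j^{a_p(c_j)}\not\subseteq\fm^{[p]}$;
\item $\prod_j(\fa_j+\fm^N)^{(1-1/N)c_j}$ is log canonical.
\end{enumerate}
\end{theorem}

The proof is in Section \ref{s:main}. It implies that $F$-pure thresholds in dimension $n$ have a gap just below any given number.

\begin{corollary}\label{c:gap}
For every $c>0$ there are $p_0$ and $\delta>0$, depending only on $n$ and $c$, such that for $p\geq p_0$ every nonzero ideal $\fa\subseteq\fm$ satisfies either
\[
\lct(\fa)\geq c\ \text{ and }\ \fpt(\fa)\geq\frac{a_p(c)}{p-1},
\qquad\text{or}\qquad
\fpt(\fa)\leq\lct(\fa)<c-\delta.
\]
\end{corollary}

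The implication from (1) to (2) in Theorem \ref{t:main} is a special case of a statement about arbitrary singularities. For an ideal $\fc$, the \emph{Frobenius root} $\fc^{[1/p]}$ is the smallest ideal $I$ with $\fc\subseteq I^{[p]}$; see \cite{BMS}. Since $\caD=\End_{R^p}(R)$, it is characterized by $\caD\cdot\fc=(\fc^{[1/p]})^{[p]}$.

\begin{theorem}\label{t:ideals}
Let $\Lambda\subset\bR_{>0}$ be a DCC set and let $\ell\geq1$. There is $p_0$, depending only on $n$, $\Lambda$ and $\ell$, such that for all $p\geq p_0$ and all $\fa^c$ with exponents in $\Lambda$,
\[
\cJ^-(\fa^c)\subseteq\Bigl(\prod_j\fa_j^{a_p(c_j)}\Bigr)^{[1/p]}+\fm^\ell.
\]
\end{theorem}

This is proved in Section \ref{s:ideals}. In the other direction, the Frobenius root is always contained in $\cJ^+(\prod_j\fa_j^{a_p(c_j)/p})$, by Lemma \ref{l:easy}.

Our bounds $p_0$ come from a compactness argument and are not effective. The DCC hypothesis is needed for (2) to imply (1) in Theorem \ref{t:main}, since $a_p(c)$ does not see a small increase in $c$. We do not know whether it is needed for the converse.

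\begin{question}
Is there a constant $C$, depending only on $n$, such that $\lct(f)-\fpt(f)\leq C/p$ for all $p$ and all $f$?
\end{question}

\subsection{Relation to earlier work}

Our starting point is the paper of Bitoun and Schedler \cite{BiS}. For a complex quasi-homogeneous isolated singularity of reduced genus $g$, they prove that the class of $1/f$ generates a submodule of length $1+g$ in local cohomology. Musta\c{t}\u{a} and Olano \cite{MO} showed that in general this is the length of the submodule generated by $\cJ^-(f)\frac1f$, and that the one generated by $1/f$ can be longer. In characteristic $p$, with divided powers allowed, Bitoun \cite{Bit} found that $g$ is replaced by the stable rank of Frobenius. The comparison of the two characteristics proposed in \cite{BiS} therefore rests on an ordinarity conjecture. Raising the pole order from $1$ to $n-1$ removes that dependence.

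\begin{remark}
Let $n\geq3$ and let $f\in\bZ[x_1,\dots,x_n]$ have an isolated singularity at the origin. For all large $p$,
\[
\caD\tfrac1{f^{n-1}}=\cJ^-(f)^{[p]}\tfrac1{f^p}.
\]
Indeed, Lemma \ref{l:easy}, applied to the divisors of one log resolution, gives $(f^{p-n+1})^{[1/p]}\subseteq\cJ^-(f)$. As $\cJ^-(f)$ contains a fixed power of $\fm$, Theorem \ref{t:ideals} and Nakayama's lemma give equality. So the ideal which computes the reduced genus in \cite{MO} is recovered from this $\caD$-module at every large prime.
\end{remark}

The comparison theorems of Hara \cite{Har} and Hara--Yoshida \cite{HY} concern the reductions of one singularity from characteristic zero, and their bound on $p$ depends on that singularity. So does the estimate $\lct-\fpt\leq C/p$ of Musta\c{t}\u{a} and Zhang \cite{MZ}. Bounds depending only on the coefficients were obtained for klt surface pairs by Cascini, Gongyo and Schwede \cite{CGS}. In all dimensions, the closest result is that of Bhatt, Hern\'andez, Miller and Musta\c{t}\u{a} \cite{BHMM}. Using ultraproducts, they show that the limits of $F$-pure thresholds as $p\to\infty$ are the log canonical thresholds of characteristic zero. That statement concerns limits, whereas Theorem \ref{t:main} decides log canonicity at a given prime.

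Several of our tools are borrowed. Section \ref{s:lift} uses the Deligne--Illusie theorem \cite{DI} together with a lemma of Hara \cite{Har}; Bhatt and Singh pointed out the relevance of the former to $F$-pure thresholds in \cite[Remark 3.6]{BhS}. Generic limits, and the device of multiplying by a power of $\fm$, come from the work of de Fernex--Musta\c{t}\u{a}, Koll\'ar and de Fernex--Ein--Musta\c{t}\u{a} \cite{dFM,Kol08,dFEM} on the ascending chain condition. The equivalence of (1) and (3) in Theorem \ref{t:main} is a large characteristic version of their results.

A generic limit only controls truncations $\fa+\fm^N$. To pass from these to $\fa$, the authors of \cite{dFEM} use the Koll\'ar--Shokurov connectedness theorem, whose usual proof needs resolution and vanishing theorems. We replace it by two arguments. In Section \ref{s:ideals} we use that the loss $pt-a_p(t)$ does not depend on the truncation, so that a single factor $\fm^N$ outweighs it. In Section \ref{s:main} we add two valuations by letting two arcs collide.

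\subsection{Notations}\label{ss:not}

We write $X=\bA^n$ and $dx=dx_1\wedge\dots\wedge dx_n$. Ideals of $R$ containing a power of $\fm$ are identified with ideals on $X$ cosupported at the origin. Definition \ref{d:lc} is also used over fields of characteristic zero. For a prime divisor $D$ over $X$ we write $A(D)=1+\ord_D(K_{-/X})$.

Let $Y\to X$ be proper and birational, with $Y$ smooth, and let $\sum D$ be a simple normal crossings (snc) divisor containing the exceptional locus. In any characteristic, every valuation satisfies
\begin{equation}\label{e:snc}
A(v)\geq\sum_Dv(D)A(D),
\end{equation}
where $v(D)$ is the value on a local equation of $D$. This expresses that snc pairs are log canonical \cite[Corollary 2.11]{Kol13}.

Finally, $\fpt(\fa)=\lim_{e\to\infty}p^{-e}\max\{a\mid\fa^a\not\subseteq\fm^{[p^e]}\}$. If $g\notin\fm^{[p]}$, then $g^{1+p+\dots+p^{e-1}}\notin\fm^{[p^e]}$ for all $e$, by flatness of Frobenius. Hence
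\begin{equation}\label{e:fpt}
\fa^a\not\subseteq\fm^{[p]}\quad\Longrightarrow\quad\fpt(\fa)\geq a/(p-1).
\end{equation}

\section{Frobenius roots in the liftable case}\label{s:lift}

The aim of this section is Proposition \ref{p:DI}, which will be applied to truncated ideals. We first record the standard upper bound for Frobenius roots, cf.\ \cite{HW}.

\begin{lemma}\label{l:easy}
Let $\fc\subseteq R$ be a nonzero ideal, $h\in\fc^{[1/p]}$ and $v$ a valuation. Then
\[
p\,(v(h)+A(v))\geq v(\fc)+A(v).
\]
In particular $v(h)+A(v)>v(\fc)/p$. Moreover $\fpt(\fa)\leq\lct(\fa)$ for every nonzero $\fa\subseteq\fm$.
\end{lemma}

\begin{proof}
We may assume $v=\ord_E$. After adding a high power of $\fm$ to $\fc$, we may also assume that $\fc$ is generated by polynomials. Then $\fc^{[1/p]}$ is generated by the $C(g\,dx)/dx$, for polynomials $g\in\fc$, where $C$ is the Cartier operator.

Let $y$ be a local equation of $E$ at its generic point, and put $m=v(g)+A(v)$. The form $g\,dx$ vanishes along $E$ to order $m-1\geq p(\lceil m/p\rceil-1)$. The operator $C$ preserves regular top forms and satisfies $C(y^p\omega)=yC(\omega)$. So $C(g\,dx)$ vanishes along $E$ to order at least $\lceil m/p\rceil-1$, which is the stated inequality.

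Iterating $e$ times, we see that $\fa^a\not\subseteq\fm^{[p^e]}$ implies $p^eA(v)\geq a\,v(\fa)$. This gives the last assertion.
\end{proof}

For the lower bound we use two facts. Let $E$ be an snc divisor on a smooth $k$-variety $Y$ of dimension $n<p$.
\begin{itemize}
\item If $(Y,E)$ lifts to $W_2(k)$, then $F_*\Omega^\bullet_Y(\log E)$ is isomorphic, in the derived category of $\cO$-modules, to the direct sum of its shifted cohomology sheaves (\cite[\S4.2]{DI}, \cite[\S10]{EV}). In particular the $p$-th power map $\cO_Y\to F_*\Omega^\bullet_Y(\log E)$ has a retraction there.
\item If $B$ is a divisor with $0\leq B\leq(p-1)E$, then $\Omega^\bullet_Y(\log E)\to\Omega^\bullet_Y(\log E)(B)$ is a quasi-isomorphism \cite[Lemma 3.3]{Har}.
\end{itemize}

\begin{proposition}\label{p:DI}
Assume $p>n$. Let $g_1,\dots,g_s$ be nonzero polynomials vanishing at the origin. Let $t_l$ be real numbers and $a_l\geq0$ integers with $a_l+n-1\leq pt_l$. Let $\pi:Y\to X$ be projective and birational, with $Y$ smooth, and put $\Delta=\sum_lt_l\,\pi^*\dv g_l$. Suppose that the support $E$ of $\Delta$ is an snc divisor and that $(Y,E)$ lifts to $W_2(k)$. If a polynomial $h$ satisfies
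\[
\ord_D(h)+A(D)\geq\ord_D(\Delta)\quad\text{for every component $D$ of $E$,}
\]
then $h\in(g_1^{a_1}\cdots g_s^{a_s})^{[1/p]}$.
\end{proposition}

\begin{proof}
Put $g=\prod_lg_l^{a_l}$ and $Z=\pi^{-1}(0)$. For $\xi\in H^n_\fm(R)$, let $\xi^p$ denote its image under Frobenius. By flatness of Frobenius, $\Ann(\xi^p)=\Ann(\xi)^{[p]}$. So $g\xi^p=0$ if and only if $(g)^{[1/p]}\xi=0$. By Matlis duality, it suffices to show that $g\xi^p=0$ implies $h\xi=0$.

\emph{Step 1: an injection on $Y$.} Set
\[
M=\lceil\Delta\rceil-E,\qquad P=\lceil p\Delta\rceil-E,\qquad\cC^\bullet=\Omega^\bullet_Y(\log E)(P).
\]
Then $M\geq0$ and $0\leq P-pM\leq(p-1)E$. By the two facts above and the projection formula, the $p$-th power map $\cO_Y(M)\to F_*\cC^\bullet$ has a retraction in the derived category. Hence
\begin{equation}\label{e:inj1}
H^n_Z(Y,\cO_Y(M))\longrightarrow\bH^n_Z(Y,\cC^\bullet)\quad\text{is injective.}
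\end{equation}

\emph{Step 2: modifying the last two terms.} Let $G=\sum_l(a_l+n-1)\pi^*\dv g_l$, so that $G\leq p\Delta$. We construct a sheaf $\cT^{n-1}$ of rational $(n-1)$-forms which contains $\cC^{n-1}$ and $\Omega^{n-1}_Y(G)$, and such that $Q=\cT^{n-1}/\cC^{n-1}$ satisfies $H^0_Z(Y,Q)=0$.

Suppose first that $a_l+n-1<pt_l$ for some $l$. Since $g_l$ vanishes on $Z$, we have $G\leq P$ along the components of $E$ contained in $Z$. Let $E_0$ be the sum of the other components. Then $G\leq P+E_0$, and we take $\cT^{n-1}=\cC^{n-1}(E_0)$. Here $Q$ is a vector bundle on the reduced scheme $E_0$, no component of which lies in $Z$. So $H^0_Z(Y,Q)=0$.

Otherwise $G=p\Delta=P+E$, and we take $\cT^{n-1}=\Omega^{n-1}_Y(G)$. The sheaf $\Omega^{n-1}_Y(\log E)(-E)$ is the kernel of the restriction map $\Omega^{n-1}_Y\to\bigoplus_D\omega_D$, where $D$ runs over the components of $E$. As $G$ is principal, $Q$ embeds in $\bigoplus_D\omega_D$. If $D\not\subseteq Z$, then $H^0_Z(\omega_D)=0$. If $D\subseteq Z$, then $D$ is a smooth projective exceptional divisor over a regular point. It is therefore ruled \cite{Abh}, and $H^0(D,\omega_D)=0$. Again $H^0_Z(Y,Q)=0$.

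Let $\cT^\bullet$ be the complex $\cC^0\to\dots\to\cC^{n-2}\to\cT^{n-1}$. The natural map $\cC^\bullet\to\cT^\bullet$ is a surjection with kernel $\cC^n[-n]$, followed by an injection with cokernel $Q[1-n]$. Since $H^0_Z(Y,\cC^n)=H^0_Z(Y,Q)=0$,
\begin{equation}\label{e:inj2}
\bH^n_Z(Y,\cC^\bullet)\longrightarrow\bH^n_Z(Y,\cT^\bullet)\quad\text{is injective.}
\end{equation}

\emph{Step 3: a complex on $X$.} For $0\leq i\leq n-1$, put
\[
\cK^i=g^{-1}(g_1\cdots g_s)^{-i}\,\Omega^i_X.
\]
With the exterior derivative, these sheaves form a complex $\cK^\bullet$ in degrees $0,\dots,n-1$. Sections of $\cK^i$ pull back to sections of $\Omega^i_Y(\sum_l(a_l+i)\pi^*\dv g_l)$. For $i\leq n-2$, this twisting divisor is integral and strictly smaller than $p\Delta$ along each component of $E$, so it is at most $P$. For $i=n-1$ it equals $G$. Thus pull-back of forms defines a morphism of complexes $\pi^{-1}\cK^\bullet\to\cT^\bullet$. It is compatible with the $p$-th power maps $\cO_X\to\cK^\bullet$ and $\cO_Y(M)\to\cT^\bullet$.

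Each $\cK^i$ is free, so its local cohomology at the origin is concentrated in degree $n$. Therefore $\bH^n_0(X,\cK^\bullet)$ embeds in $H^n_0(X,g^{-1}\cO_X)$. Now assume $g\xi^p=0$. Then $\xi$ maps to zero in $\bH^n_0(X,\cK^\bullet)$, hence in $\bH^n_Z(Y,\cT^\bullet)$. By \eqref{e:inj1} and \eqref{e:inj2}, the image of $\xi$ in $H^n_Z(Y,\cO_Y(M))$ is zero.

The hypothesis on $h$ says that $\pi^*(h\,dx)$ is a section of $\omega_Y(-M)$. So multiplication by $h\,dx$ factors as
\[
\cO_X\to R\pi_*\cO_Y(M)\to R\pi_*\omega_Y\to\omega_X,
\]
where the last arrow is the trace. Taking $n$-th local cohomology at the origin gives $h\xi=0$.
\end{proof}

\section{Proof of Theorem \ref{t:ideals}}\label{s:ideals}

We argue by contradiction. A sequence of counterexamples with $p\to\infty$ has a limit in characteristic zero. The limit provides two levels of truncation. We apply Lemma \ref{l:easy} at the first and Proposition \ref{p:DI} at the second.

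\subsection{Generic limits}\label{ss:limits}

Let $k_i$ be algebraically closed fields of characteristics $p_i\to\infty$, and let $R_i=k_i[[x_1,\dots,x_n]]$. Suppose given products $\fa_i^{c_i}=\prod_j\fa_{i,j}^{c_{i,j}}$ on $R_i$, with $c_{i,j}\in\Lambda$ and with $\sum_jc_{i,j}$ bounded. A DCC set has a least element, and every sequence in it has a nondecreasing subsequence. After passing to a subsequence, we may thus assume that the number $r\geq1$ of factors is constant and that
\begin{equation}\label{e:c}
c_{i,j}\leq c_j:=\lim_{i\to\infty}c_{i,j},\qquad\lceil c_{i,j}\rceil=\lceil c_j\rceil.
\end{equation}
We write $c$ for the tuple of limits.

Fix a nonprincipal ultrafilter on the indices $i$; the words ``almost all'' refer to it. The ultraproduct $K$ of the $k_i$ is algebraically closed of characteristic zero. Put $R_K=K[[x_1,\dots,x_n]]$. For each $N$, the ring $R_K/\fm^N$ is the ultraproduct of the $R_i/\fm^N$. The images of the $\fa_{i,j}$ define ideals in these rings, compatible as $N$ varies. By completeness they are the images of one ideal $\fa_j\subseteq\fm\subset R_K$, which may be zero. We write
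\[
\fb_{N,j}=\fa_j+\fm^N,\qquad\fb_{i,N,j}=\fa_{i,j}+\fm^N,
\]
and $\fb_N^t=\prod_j\fb_{N,j}^{t_j}$, $\fb_{i,N}^t=\prod_j\fb_{i,N,j}^{t_j}$.

\begin{lemma}\label{l:spread}
Fix $N\geq1$. There are a finite set $V_N$ of valuations of $R_K$ and, for almost all $i$, valuations $v_i$ of $R_i$ indexed by $v\in V_N$, with the following properties.
\begin{enumerate}
\item $A(v_i)=A(v)$, $v_i(\fm)=v(\fm)$ and $v_i(\fb_{i,N,j})=v(\fb_{N,j})$.
\item For all exponents $q$ and $t$, the ideals $\cJ^\pm(\fm^q\fb_N^t)$ are defined by the inequalities for $v\in V_N$ alone. Likewise $\cJ^\pm(\fm^q\fb_{i,N}^t)$ are defined by those for the $v_i$.
\item For fixed $q\geq0$ and $\ell$, the image of $\cJ^\pm(\fm^q\fb_N^c)$ in $R_K/\fm^\ell$ is the ultraproduct of the images of the $\cJ^\pm(\fm^q\fb_{i,N}^c)$.
\item For fixed $q\geq0$ and almost all $i$, writing $p=p_i$, we have
\[
\cJ^-(\fm^q\fb_{i,N}^c)\subseteq\Bigl(\fm^{a_p(q)}\prod_j\fb_{i,N,j}^{a_p(c_j)}\Bigr)^{[1/p]}.
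\]
\end{enumerate}
\end{lemma}

\begin{proof}
Choose a projective log resolution $\pi:Y\to\bA^n_K$ of $\fm\prod_j\fb_{N,j}$ which is an isomorphism away from the origin. Let $V_N$ consist of the $\ord_D$, for the components $D$ of $\pi^{-1}(0)$.

These data, together with bases of the spaces $\fb_{N,j}/\fm^N$, are defined over a finitely generated subring $S\subset K$. After inverting an element, $S$ is smooth over $\bZ$, the model of $Y$ is smooth over $S$, and the exceptional divisor has relative simple normal crossings. We may also assume that every geometric fiber is a log resolution with the same components and multiplicities.

Since $S$ is finitely presented over $\bZ$, the inclusion $S\subset K$ is induced by homomorphisms $\sigma_i:S\to k_i$, defined for almost all $i$. For almost all $i$ they carry the model of $\fb_{N,j}$ to $\fb_{i,N,j}$. Base change along $\sigma_i$ gives log resolutions $Y_i\to\bA^n_{k_i}$, and so valuations $v_i$ satisfying (1). Property (2) follows from \eqref{e:snc}.

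By (2), the ideals in (3) are direct images of line bundles on $Y$ and $Y_i$ which come from one line bundle over $S$. After localizing $S$, the formation of this direct image, and of its image modulo $\fm^\ell$, commutes with base change. This proves (3).

For (4), consider a factor $\fc^t$ of $\fm^q\fb_N^c$ with $t>0$. Choose $\lceil t\rceil$ general $K$-linear combinations of polynomial generators of $\fc$, and give them the weights $1,\dots,1,t+1-\lceil t\rceil$. Doing so for every factor, we get polynomials $g_l$ with weights $t_l\in(0,1]$. By Bertini's theorem in characteristic zero, the strict transforms of the $\dv g_l$ are smooth, have no common components, and form an snc divisor with $\pi^{-1}(0)$. Moreover $\sum_lt_lv(g_l)=v(\fm^q\fb_N^c)$ for $v\in V_N$. Enlarge $S$, keeping it smooth over $\bZ$, so that all this holds over $S$.

By smoothness, $\sigma_i$ lifts to $W_2(k_i)$. Hence so does $Y_i$, together with this snc divisor. For almost all $i$ we can thus apply Proposition \ref{p:DI} with $a_l=\lfloor pt_l\rfloor-n+1\geq0$. Its conditions along the strict transforms hold for every $h$, because $t_l\leq1$. The remaining conditions define $\cJ^-(\fm^q\fb_{i,N}^c)$, which contains a power of $\fm$ and so is generated by polynomials. Finally, the $a_l$ belonging to a factor $\fc^t$ add up to $a_p(t)$. This gives (4).
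\end{proof}

\subsection{Stabilization in characteristic zero}

The next lemma concerns only the limit.

\begin{lemma}\label{l:stab}
Let $\phi:R_K\to K$ be a linear form which vanishes on $\fm^\ell$. Assume that $\phi(\cJ^-(\fb_N^c))\neq0$ for all $N$. Then there are $q\geq0$ and $N_0\geq1$ such that
\[
\phi(\cJ^-(\fm^q\fb_N^c))\neq0\ \text{ for all }N,\qquad\phi(\cJ^+(\fm^q\fb_{N_0}^c))=0.
\]
\end{lemma}

\begin{proof}
No $\fa_j$ is zero. Otherwise the $\fm$-adic valuation would give $\cJ^-(\fb_N^c)\subseteq\fm^\ell$ for large $N$.

By Lemma \ref{l:spread}(2), the ideal $\cJ^-(\fm^t\fb_N^c)$ is a decreasing, left continuous step function of $t$. It lies in $\fm^\ell$ for large $t$. So there is a largest $t=q_N\geq0$ for which $\phi$ does not vanish on it. The sequence $q_N$ is nonincreasing. Its limit $q$ has the first required property.

For $q'>q$ and $N$ large we have $q'>q_N$. Since $\cJ^+(\fm^{q'}\fa^c)\subseteq\cJ^-(\fm^{q'}\fb_N^c)$, we obtain
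\begin{equation}\label{e:kill}
\phi(\cJ^+(\fm^{q'}\fa^c))=0\quad\text{for all }q'>q.
\end{equation}

We claim that this also holds for $q'=q$. Let $0\neq h\in\cJ^+(\fm^q\fa^c)$, and take a log resolution $W\to\Spec R_K$ of $h\,\fm\prod_j\fa_j$ \cite{Tem}. Recall that the divisors over $\Spec R_K$ centered at $\fm$ are those over $\bA^n_K$ centered at the origin, with the same log discrepancies, and that \eqref{e:snc} holds on $W$; see \cite[\S2]{dFM}. For a component $D$ of the snc divisor on $W$, put
\[
\psi(D)=\ord_D(h)+A(D)-\ord_D(\fm^q\fa^c).
\]
If $D$ lies in the closed fiber, then $\psi(D)>0$ by assumption. Any other $D$ meets some component $D'$ of the closed fiber, by properness. For an integer $T\geq1$, the monomial valuation with weights $1$ and $T$ along $D'$ and $D$ is centered at $\fm$. Hence $\psi(D')+T\psi(D)>0$ for all $T$, and so $\psi(D)\geq0$.

Choose $\epsilon>0$ with $\psi(D)>\epsilon\ord_D(\fm)$ for all $D$ in the closed fiber. Every valuation is positive on one of these components. So \eqref{e:snc} gives $h\in\cJ^+(\fm^{q+\epsilon}\fa^c)$, and $\phi(h)=0$ by \eqref{e:kill}. This proves the claim.

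For each valuation $v$ we have $v(\fb_{N,j})=v(\fa_j)$ when $N$ is large. Therefore $\cJ^+(\fm^q\fa^c)$ is the intersection of the decreasing sequence of ideals $\cJ^+(\fm^q\fb_N^c)$. As $R_K$ is complete, Chevalley's lemma provides $N_0$ with
\[
\cJ^+(\fm^q\fb_{N_0}^c)\subseteq\cJ^+(\fm^q\fa^c)+\fm^\ell,
\]
and $\phi$ vanishes on the right-hand side.
\end{proof}

\subsection{Removing the truncation}

\begin{proof}[Proof of Theorem \ref{t:ideals}]
Suppose that there are counterexamples $\fa_i^{c_i}$ with $p_i\to\infty$. Since $\cJ^-(\fa_i^{c_i})\not\subseteq\fm^\ell$, the $\fm$-adic valuation gives $\sum_jc_{i,j}<n+\ell$. We are thus in the situation of Subsection \ref{ss:limits}. By \eqref{e:c}, $a_{p_i}(c_{i,j})\leq a_{p_i}(c_j)$. So there are linear forms $\phi_i:R_i\to k_i$ which are nonzero on $\cJ^-(\fa_i^{c_i})$, and which vanish on $\fm^\ell$ and on
\[
I_i:=\Bigl(\prod_j\fa_{i,j}^{a_{p_i}(c_j)}\Bigr)^{[1/p_i]}.
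\]
Let $\phi:R_K/\fm^\ell\to K$ be their ultraproduct.

Fix $N$. By \eqref{e:c}, for large $i$ we have $\lceil v(\fb_N^{c_i})\rceil=\lceil v(\fb_N^c)\rceil$ for all $v$ in the finite set $V_N$. Parts (1) and (2) of Lemma \ref{l:spread} then give, for almost all $i$,
\[
\cJ^-(\fa_i^{c_i})\subseteq\cJ^-(\fb_{i,N}^{c_i})=\cJ^-(\fb_{i,N}^c).
\]
By part (3), $\phi$ is nonzero on $\cJ^-(\fb_N^c)$. This holds for every $N$, so Lemma \ref{l:stab} provides $q$ and $N_0$.

Choose $C$ such that $pt-a_p(t)\leq C$ for all primes $p$ and all $t\in\{q,c_1,\dots,c_r\}$. Then choose $N\geq N_0$ such that
\begin{equation}\label{e:N}
Nv(\fm)\geq(C+1)\Bigl(v(\fm)+\sum_jv(\fb_{N_0,j})\Bigr)\quad\text{for all }v\in V_{N_0}.
\end{equation}
We apply Lemma \ref{l:spread} at the two levels $N_0$ and $N$. Fix an index $i$ for which its conclusions hold and
\begin{equation}\label{e:two}
\phi_i(\cJ^-(\fm^q\fb_{i,N}^c))\neq0,\qquad\phi_i(\cJ^+(\fm^q\fb_{i,N_0}^c))=0.
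\end{equation}
Write $p=p_i$, $b=a_p(q)$ and $a_j=a_p(c_j)$. We may assume $b\geq0$ and $a_j\geq1$.

Expand the product $\prod_j(\fa_{i,j}+\fm^N)^{a_j}$. Every term but one has a factor $\fm^N$. Hence
\[
\fm^b\prod_j\fb_{i,N,j}^{a_j}\subseteq\prod_j\fa_{i,j}^{a_j}+\fd,
\qquad\text{where}\quad\fd=\fm^{b+N}\prod_j\fb_{i,N_0,j}^{a_j-1}.
\]
For $v\in V_{N_0}$, the choice of $C$ and \eqref{e:N} give
\[
v_i(\fd)\geq(pq-C+N)\,v(\fm)+\sum_j(pc_j-C-1)\,v(\fb_{N_0,j})\geq p\,v_i(\fm^q\fb_{i,N_0}^c).
\]
By Lemmas \ref{l:easy} and \ref{l:spread}(2), it follows that $\fd^{[1/p]}\subseteq\cJ^+(\fm^q\fb_{i,N_0}^c)$. Frobenius roots commute with sums of ideals. So Lemma \ref{l:spread}(4) yields
\[
\cJ^-(\fm^q\fb_{i,N}^c)\subseteq I_i+\cJ^+(\fm^q\fb_{i,N_0}^c).
\]
Since $\phi_i(I_i)=0$, this contradicts \eqref{e:two}.
\end{proof}

\section{Proof of Theorem \ref{t:main} and its consequences}\label{s:main}

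Lemma \ref{l:easy} shows that condition (2) of Theorem \ref{t:main} implies log canonicity after lowering the exponents by $O(1/p)$. It remains to remove this error.

\subsection{Sums of valuations}

We use Zhu's extension to positive characteristic of the correspondence of Ein, Lazarsfeld and Musta\c{t}\u{a} between arcs and valuations \cite[Theorem A]{Zhu}. It states the following. The order of vanishing along an irreducible closed cylinder of arcs, not dominating $X$, is a multiple $u$ of a divisorial valuation, and $A(u)$ is at most the codimension of the cylinder. Conversely, every such $u$ arises from a cylinder of codimension $A(u)$.

Let $\fc_0=\fm$ and let $\fc_1,\dots,\fc_r\subseteq\fm$ be nonzero ideals of $R$. For $\mu\in\bZ_{\geq1}^{r+1}$, let $\kappa(\mu)$ be the codimension of the set of arcs on $X$ along which each $\fc_j$ vanishes to order at least $\mu_j$. These arcs are centered at the origin, and Zhu's theorem gives
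\begin{equation}\label{e:kappa}
\kappa(\mu)=\min\{A(u)\mid u\text{ a valuation with }u(\fc_j)\geq\mu_j\text{ for all }j\}.
\end{equation}
The following lemma plays the role that Musta\c{t}\u{a}'s summation formula \cite{Mus} has in characteristic zero.

\begin{lemma}\label{l:sum}
For any valuations $v$ and $w$ there is a valuation $u$ such that
\[
A(u)\leq A(v)+A(w),\qquad u(\fc_j)\geq v(\fc_j)+w(\fc_j)\quad(0\leq j\leq r).
\]
\end{lemma}

\begin{proof}
By \eqref{e:kappa}, it suffices to show that $\kappa(\mu+\mu')\leq\kappa(\mu)+\kappa(\mu')$. Choose $L\geq\max_j(\mu_j+\mu'_j)$. Adding $\fm^L$ to the $\fc_j$ changes none of the three numbers, so we may regard the $\fc_j$ as polynomial ideals.

Let $\Gamma(\mu)\subseteq(k[z]/z^L)^n$ be the closed set of jets satisfying the conditions given by $\mu$. It has codimension $\kappa(\mu)$. Each of its irreducible components is stable under $z\mapsto\lambda z$ and consists of jets centered at the origin. Letting $\lambda\to0$, we see that each component contains the zero jet.

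Let $U\cong\bA^{2nL}$ be the space of $n$-tuples $\gamma(z)$ of polynomials of degree less than $2L$. Define $W\subseteq U\times\bA^1$ to be the set of pairs $(\gamma,\epsilon)$ such that
\[
z^{\mu_j}(z-\epsilon)^{\mu'_j}\ \text{ divides }\ g(\gamma(z))\quad\text{for all $j$ and all polynomials $g\in\fc_j$.}
\]
This set is closed, since the divisors are monic in $z$. Its fiber $W_0$ over $\epsilon=0$ has codimension $\kappa(\mu+\mu')$ in $U$.

By the Chinese remainder theorem, Taylor expansion at $0$ and at $\epsilon$ identifies the part of $W$ over $\epsilon\neq0$ with $\Gamma(\mu)\times\Gamma(\mu')\times(\bA^1\setminus\{0\})$. Let $W'$ be the closure of a component of maximal dimension of this part. It contains $(0,\epsilon)$ for all $\epsilon\neq0$, hence also $(0,0)$. So its fiber over $0$ is nonempty, and
\[
\dim W_0\geq\dim W'-1=2nL-\kappa(\mu)-\kappa(\mu').\qedhere
\]
\end{proof}

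\begin{remark}\label{r:centers}
Suppose that the $\fa_j$ are ideals on a smooth $n$-dimensional variety, and that $A(D)<\ord_D(\fa^c)$ for a divisor $D$ whose center contains the closed point $x$. For $T\geq1$, the cylinder of $T\ord_D$ lies in a component, of codimension at most $TA(D)$, of the set of arcs along which each $\fa_j$ has order at least $T\ord_D(\fa_j)$. This component is closed and stable under rescaling, so it contains the constant arc at $x$. Requiring arcs to be centered at $x$ raises its codimension by at most $n$. For large $T$, Zhu's theorem thus gives a valuation $u$ centered at $x$ with $A(u)<u(\fa^c)$. Hence Definition \ref{d:lc} agrees with the usual notion of log canonicity at $x$.
\end{remark}

\subsection{Finite determinacy}

\begin{proposition}\label{p:det}
Let $\Lambda\subset\bR_{>0}$ be a DCC set. There is $N_1\geq2$, depending only on $n$ and $\Lambda$, with the following property. If $p\geq N_1$, $c_j\in\Lambda$, and $\prod_j(\fa_j+\fm^{N_1})^{(1-1/N_1)c_j}$ is log canonical, then $\fa^c$ is log canonical.
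\end{proposition}

\begin{proof}
Otherwise there are integers $m_i\to\infty$, with $m_i\geq2$, and counterexamples $\fa_i^{c_i}$ for $N_1=m_i$. The $\fm$-adic valuation gives $\sum_jc_{i,j}\leq2n$, so we can form the limit of Subsection \ref{ss:limits}.

For fixed $N$ and large $i$, the product $\fb_{i,N}^{(1-1/m_i)c_i}$ is log canonical. Passing to the limit in the finitely many inequalities given by $V_N$, we find that $\fb_N^c$ is log canonical. So Lemma \ref{l:stab} applies to $\phi(h)=h(0)$. Let $q$ and $N_0$ be as in that lemma, and put $N=N_0+1$.

By Lemma \ref{l:spread}, for almost all $i$ the product $\fm^q\fb_{i,N}^c$ is log canonical, and there is a valuation $v$ of $R_i$ with $A(v)\leq v(\fm^q\fb_{i,N_0}^c)$. Fix such an $i$. Then
\[
A(v)\leq v(\fm^q\fb_{i,N_0}^c)\leq v(\fm^q\fb_{i,N}^c)\leq A(v).
\]
Thus $v(\fb_{i,N_0,j})=v(\fb_{i,N,j})$ for every $j$, which forces
\begin{equation}\label{e:v}
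v(\fa_{i,j})\leq N_0v(\fm)<Nv(\fm),\qquad A(v)=v(\fm^q\fa_i^c).
\end{equation}

Since $\fa_i^{c_i}$ is not log canonical and $c_{i,j}\leq c_j$, there is a valuation $w$ with $A(w)<w(\fa_i^c)$. By \eqref{e:v}, we can choose an integer $T$ so large that $NTv(\fm)\geq Tv(\fa_{i,j})+w(\fa_{i,j})$ for all $j$. Apply Lemma \ref{l:sum} to $Tv$ and $w$, with $\fc_j=\fa_{i,j}$. The resulting valuation $u$ satisfies $u(\fm)\geq Tv(\fm)$ and
\[
u(\fb_{i,N,j})=\min\{u(\fa_{i,j}),Nu(\fm)\}\geq Tv(\fa_{i,j})+w(\fa_{i,j}).
\]
Therefore
\[
u(\fm^q\fb_{i,N}^c)\geq Tv(\fm^q\fa_i^c)+w(\fa_i^c)>TA(v)+A(w)\geq A(u).
\]
This contradicts the log canonicity of $\fm^q\fb_{i,N}^c$.
\end{proof}

\subsection{The criteria}

\begin{proof}[Proof of Theorem \ref{t:main}]
Let $N$ be the integer $N_1$ of Proposition \ref{p:det}. Then (3) implies (1) when $p\geq N$. Theorem \ref{t:ideals} with $\ell=1$ shows that (1) implies (2) for large $p$.

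Let $\lambda=\min\Lambda$. For $t\in\Lambda$ we have
\[
pt-a_p(t)\leq n+(n-1)t\leq n(1+1/\lambda)\,t.
\]
So $a_p(t)/p\geq(1-1/N)t$ as soon as $p\geq Nn(1+1/\lambda)$. If (2) holds, then $1$ lies in the Frobenius root of $\prod_j\fa_j^{a_p(c_j)}$. Lemma \ref{l:easy} then gives $A(v)\geq(1-1/N)v(\fa^c)$ for every valuation $v$, which implies (3).
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:gap}]
Apply Theorem \ref{t:main} with $\Lambda=\{c\}$, and put $\delta=c/N$. If $\fa^c$ is log canonical, then (2) and \eqref{e:fpt} give the first alternative. If not, then (3) fails, so $\lct(\fa)\leq\lct(\fa+\fm^N)<c-\delta$. Lemma \ref{l:easy} gives $\fpt(\fa)\leq\lct(\fa)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:hyp}]
Theorem \ref{t:main} with $\Lambda=\{1\}$ shows that (1) implies (2). By \eqref{e:fpt}, (2) implies (4). Take $\delta$ from Corollary \ref{c:gap} with $c=1$. Then (4) implies (5) for large $p$, and (5) implies (1).

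Finally, (3) says that $\caD f^{p-n+1}=R$. The ideal $\fm^{[p]}$ is stable under $\caD$, and any element outside it has an iterated partial derivative which is a unit. So (3) is equivalent to (2).
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:lci}]
If $r=0$, both conditions hold. Otherwise put $n=d+r$, $I=(f_1,\dots,f_r)$ and $f=f_1\cdots f_r$. We use inversion of adjunction in the form proved by Ishii and Reguera in all characteristics \cite[\S3]{IR}. For a normal local complete intersection $Z$ of codimension $r$ in a smooth variety $X'$, it states that $\mld(z;Z)=\mld(z;X',I_Z^r)$. Embedding $Z$ near $z$ in a smooth variety of dimension $n$, we see that $Z$ is log canonical at $z$ if and only if $I^r$ is log canonical.

We claim that this holds if and only if $f$ is log canonical. One direction follows from $f\in I^r$. For the other, suppose $A(w)<\sum_jw(f_j)$, and let $m=\max_jw(f_j)$. Consider $\kappa$ for the ideals $\fc_j=(f_j)$. Raising one $\mu_j$ with $j\geq1$ by one imposes a single further equation, which holds at the zero jet. So it raises $\kappa$ by at most one. Hence
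\[
\kappa(1,m,\dots,m)\leq A(w)+\sum_j(m-w(f_j))<rm.
\]
By \eqref{e:kappa}, $I^r$ is not log canonical. This proves the claim.

Choose $p_1$ large enough that Theorem \ref{t:hyp} applies in all dimensions up to $2d$. If $f$ is log canonical, the $\fm$-adic valuation gives $2r\leq n$, so $n\leq2d$. Then $f^{p-n+1}\notin\fm^{[p]}$, and a fortiori $f^{p-2d+1}\notin\fm^{[p]}$.

Conversely, suppose $f^{p-2d+1}\notin\fm^{[p]}$. Comparing orders gives $2r(p-2d+1)\leq(d+r)(p-1)$, that is, $r(p-4d+3)\leq d(p-1)$. If $p$ is large in terms of $d$, this forces $r\leq d$, so again $n\leq2d$. By \eqref{e:fpt}, $\fpt(f)\geq1-\frac{2d-2}{p-1}$. After increasing $p_1$, condition (5) of Theorem \ref{t:hyp} holds, and $f$ is log canonical.
\end{proof}

\end{document}
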